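\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,booktabs}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{hyp}{Assumption}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}}

\begin{document}

\title{Non-defectivity of Secant Varieties of Forms with Arbitrary Summands in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study sums of forms of degree $d$ in $n$ variables, where each summand has a prescribed shape and depends on at most $k$ linear forms. A symmetry argument shows that counting parameters gives the dimension of the set of such sums, except possibly when the number of summands is close to the generic rank. We close this gap for $d\ge 4$ and $n\ge n_0(d,k)$. All secant varieties and all joins then have the expected dimension, whatever the shapes. The proof rests on a general position theorem for subspaces of bounded dimension, obtained from the theory of strength, and on two configurations of tangent spaces that reduce the problem to that case. As an application, the conjecture of Arrondo and Bernardi (2011) on sums of products of linear forms holds in each degree $d\ge4$ for all but finitely many $n$.

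\medskip
\noindent\textbf{Keywords:} secant variety, generic rank, Chow variety, strength.
\end{abstract}

\section{Introduction}

The dimension of the set of sums of $s$ forms of a given shape is known for only a few shapes. For $d$-th powers of linear forms, Alexander and Hirschowitz (1995) proved that it is given by a count of parameters, outside a short list of exceptions. The shape $\ell_1^{d-1}\ell_2$ is also understood (Bernardi et al., 2009; Abo and Vannieuwenhoven, 2018). Many other shapes arise in practice: products of $d$ linear forms, other monomials in linear forms, forms in a few variables, or determinants. For products, Arrondo and Bernardi (2011) conjectured that the count of parameters is correct whenever $d\ge3$. To our knowledge, there is no degree $d\ge4$ in which their conjecture has been established for infinitely many numbers of variables.

\medskip
We treat all these shapes at once, when the number $n$ of variables is large. Suppose that $d\ge 4$ and that each summand depends on at most $k$ linear forms. We prove that the count of parameters is correct for every $s$ as soon as $n\ge n_0(d,k)$. The summands may have different shapes, and $n_0$ does not depend on them.

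\medskip
By Terracini's lemma, the problem is to show that general tangent spaces are in general position. These spaces have dimension of order $n$, and symmetry alone shows that they are independent until their sum has codimension of order $n^2$. The difficulty lies in the last few spaces. We first solve the analogous problem for subspaces of bounded dimension. If a general translate of such a subspace is badly placed with respect to a given sum, then that sum is annihilated by a polynomial of bounded strength, which a dimension count rules out.

\medskip
We then reduce tangent spaces to that case. We filter the space of forms by a flag of bounded length, and we arrange the tangent spaces so that every graded part receives many subspaces of bounded dimension. Two configurations make this possible. The first moves a prescribed number of dimensions from one graded part to another. The second supplies subspaces of bounded dimension to the lowest part. Both are built from the approximate result, so the proof needs neither an induction on $n$ nor a computer verification.

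\medskip
The result has two limitations. The threshold $n_0$ is very large, and we do not compute it. In each degree, finitely many values of $n$ therefore remain open in the Arrondo--Bernardi conjecture. Moreover, our proof does not cover general shapes in degree three. In degree two, the statement is false.

\medskip
This paper belongs to the literature on secant defectivity. The Arrondo--Bernardi conjecture is known for ternary forms (Abo, 2014), for small $s$ (Torrance, 2017), and for cubics and quaternary forms (Torrance and Vannieuwenhoven, 2021). Sums of monomials in linear forms were studied by Catalisano et al.\ (2017), and sums of binary forms by Carlini (2006). The closest general result is that of Blomenhofer and Casarotti (2023), who build on \AA dlandsvik (1988). For an invariant variety of dimension $N$ in an irreducible representation, they decide all but about $2N$ values of $s$. Our Proposition \ref{prop:sym} is their argument, adapted to several subspaces and to reducible representations. Filtering by subspaces is the Horace method of Hirschowitz (1985). Ballico (2024) and Abo et al.\ (2024) combined that method with the Blomenhofer--Casarotti bound for Segre--Veronese varieties. Our first configuration plays the role of the nilpotent degenerations of Hartshorne and Hirschowitz (1982). Our second replaces the differential Horace lemma of Alexander and Hirschowitz (2000), whose asymptotic theorem concerns the opposite regime of fixed $n$ and large $d$. Finally, Proposition \ref{prop:strength} is an instance of the universality of polynomials of high strength (Bik, Draisma and Eggermont, 2019; Kazhdan and Ziegler, 2020), and its proof uses a device of Draisma (2019). We prove all these ingredients in the form in which we need them.

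\medskip
Section 2 introduces the notation, the shapes and our assumptions. Section 3 gives the results that follow from symmetry and strength. Section 4 states the main theorems and describes the two configurations. Section 5 applies the theorems to specific decompositions. The appendix contains all the proofs.

\section{Setup}

\subsection{Forms, patterns and pieces}

We work over $\C$. A property holds for general parameters if it holds on a nonempty Zariski-open set. Let $V$ be a vector space of dimension $n$. Forms of degree $\delta$ are the elements of $S^\delta V$, and we let
$$\sigma_\delta(n):=\dim S^\delta V=\binom{n+\delta-1}{\delta}.$$
We identify $(S^\delta V)^*$ with the homogeneous polynomial functions of degree $\delta$ on $V$, through $\langle F,v^\delta\rangle=F(v)$. For $v\in V$ and $y\in S^{\delta-1}V$, we then have
\begin{equation}\label{eq:deriv}
\langle \partial_vF,y\rangle=\delta\,\langle F,vy\rangle .
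\end{equation}
For $\delta\ge2$, the \emph{strength} of $F\in(S^\delta V)^*$ is the least $r$ such that $F=\sum_{i=1}^r a_ib_i$, with $a_i$ and $b_i$ homogeneous of positive degree.

\medskip
Fix $d$ and $k$, and let $E=\C^k$. A \emph{pattern} is a pair $\pi=(A,U)$ of subspaces such that
$$U\subset S^{d-1}E,\qquad E\cdot U\subset A\subset S^dE.$$
An injective linear map $\iota:E\to V$ induces maps on symmetric powers, also denoted by $\iota$. The corresponding \emph{piece} is
$$L_\pi(\iota;V):=\iota(A)+\iota(U)\cdot V\ \subset\ S^dV .$$
If $\iota(E)\subset P$ and $V=P\oplus T$, grading by the degree in $T$ gives
\begin{equation}\label{eq:split}
L_\pi(\iota;V)=L_\pi(\iota;P)\oplus\iota(U)\cdot T,\qquad \iota(U)\cdot T\simeq U\otimes T .
\end{equation}
In particular, every piece of pattern $\pi$ has dimension
$$N_\pi(n):=\dim A+(n-k)\dim U\le\kappa n,\qquad \kappa:=\sigma_d(k)+\sigma_{d-1}(k).$$
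The pieces of a given pattern are the $\GL(V)$-translates of any one of them.

\subsection{Shapes of summands}

A shape is described by the variety $X\subset S^dV$ of the forms having that shape.

\begin{hyp}\label{hyp:shape}
(Summands in at most $k$ variables) The variety $X$ is closed, irreducible and stable under $\GL(V)$. Each of its elements belongs to $S^dP$ for some subspace $P\subset V$ of dimension at most $k$.
\end{hyp}

Such an $X$ is a cone, and all dimensions below are affine. The following families satisfy Assumption \ref{hyp:shape}.

\paragraph{Monomials in linear forms.} For positive integers $d_1+\dots+d_r=d$, let $X$ be the set of the forms $\ell_1^{d_1}\cdots\ell_r^{d_r}$, with $\ell_i\in V$. This is the Veronese variety if $r=1$ and the Chow variety if $r=d$.

\paragraph{Substitutions in a fixed form.} For any $f\in S^dE$, let $X$ be the closure of the set of the forms $f(\ell_1,\dots,\ell_k)$. One may for instance take a determinant or a permanent.

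\paragraph{Forms in few variables.} More generally, $f$ may range over any irreducible subvariety of $S^dE$. If it ranges over all of $S^dE$, then $X$ consists of all the forms that can be written in $k$ variables.

\subsection{Restriction on the degree}

\begin{hyp}\label{hyp:deg}
(Degree at least four) $d\ge4$.
\end{hyp}

Some restriction is necessary. For $d=2$, sums of two squares form a variety of dimension $2n-1$ instead of $2n$, however large $n$ is. A lower bound on $n$ is necessary as well, because the exceptions of Alexander and Hirschowitz include quartics in three, four and five variables.

\section{General position using symmetry and strength}

\subsection{Sums that are far from filling the space}

Our first result applies to any group action.

\begin{prop}\label{prop:sym}
Let a connected algebraic group $G$ act linearly on a finite-dimensional space $M\neq0$, and let $D$ be the least dimension of a nonzero $G$-stable subspace. Let $Y_1,\dots,Y_\tau\subset M$ have dimension at most $q$, and take $s_i$ general $G$-translates of $Y_i$ for each $i$.
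\begin{enumerate}
\item[(a)] If $\sum_i s_i\dim Y_i+\tau q^2\le D$, their sum is direct.
\item[(b)] If $M$ is irreducible, $\tau=1$, $\dim Y_1=q\ge1$ and $s_1\ge \dim M/q+q$, their sum is $M$.
\end{enumerate}
\end{prop}

For pieces in $S^dV$, we have $q=O(n)$. Proposition \ref{prop:sym} then settles the cases where the total dimension of the pieces differs from $\sigma_d(n)$ by more than a constant times $n^2$. It does not determine the generic rank.

\subsection{Subspaces of bounded dimension}

The next two results give an exact answer when the subspaces to be added have bounded dimension.

\begin{prop}\label{prop:strength}
Let $\delta\ge2$, $Y\subset S^\delta\C^p$ and $\dim V\ge p$. Suppose that the subspace $H\subset(S^\delta V)^*$ has no nonzero element of strength at most $r(\delta,p):=\delta\,\sigma_\delta(p)^2$. Then, for a general $\iota:\C^p\to V$, the restriction map $H\to\iota(Y)^*$ has rank $\min(\dim H,\dim Y)$.
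\end{prop}

The hypothesis does not bound $\dim H$, and it is inherited by the subspaces of $H$. Hence, once the annihilator of a sum satisfies it, we may add general translates of $Y$ one after the other. Each of them lowers the codimension of the sum by $\dim Y$, until the whole space is reached. The hypothesis holds as soon as the sum contains enough general translates of anything nonzero.

\begin{prop}\label{prop:kill}
Let $\delta\ge2$ and $r\ge1$. Let $Y_1,\dots,Y_t$ be nonzero subspaces of $S^\delta V$, and let $g_1,\dots,g_t\in\GL(V)$ be general.
\begin{enumerate}
\item[(a)] If $t>2rn^{\delta-1}$, no nonzero $F\in(S^\delta V)^*$ of strength at most $r$ annihilates all the $g_iY_i$.
\item[(b)] If $t>4rn^{\delta-1}$, no nonzero $F\in(S^{\delta+1}V)^*$ of strength at most $r$ annihilates all the $(g_iY_i)\cdot V$.
\end{enumerate}
\end{prop}

\section{General position for arbitrary patterns}

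\subsection{Main result}

\begin{thm}\label{thm:main}
Suppose that Assumption \ref{hyp:deg} holds. There exists $n_0(d,k)\ge k$ such that for all $n\ge n_0(d,k)$, all $s\ge1$, all patterns $\pi_1,\dots,\pi_s$ and general maps $\iota_1,\dots,\iota_s:E\to V$,
$$\dim\sum_{i=1}^sL_{\pi_i}(\iota_i;V)=\min\Big(\sum_{i=1}^sN_{\pi_i}(n),\ \sigma_d(n)\Big).$$
\end{thm}

To see the idea, consider a hyperplane $V'\subset V$ and a piece with $\iota(E)\subset V'$. By \eqref{eq:split}, its image in $S^dV/S^dV'$ is a copy of $U$, which has bounded dimension. Proposition \ref{prop:strength} therefore applies in that quotient. Two obstacles remain. The dimensions sent to the quotient must add up to exactly the dimension of the quotient. Moreover, the subspace $S^dV'$ only receives subspaces whose dimension is of order $n$.

\subsection{Two configurations}

Fix a pattern $\pi=(A,U)$ with $U\ne0$, and write $N=N_\pi$. All the pieces in this subsection have pattern $\pi$. The following result deals with the first obstacle.

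\begin{prop}\label{prop:transfer}
Suppose that Assumption \ref{hyp:deg} holds. There is a finite set $\mathcal P$ of pairs $(p,c)$, with $p\ge k$, such that the integers $\rho(p,c):=cN(p)-\sigma_d(p)$ are positive and have greatest common divisor one, and such that for each $(p,c)\in\mathcal P$:
\begin{enumerate}
\item[(i)] $c$ general pieces in $S^d\C^p$ span that space;
\item[(ii)] $c$ general pieces in $S^d\C^{p+1}$ are independent;
\item[(iii)] $\iota_1(U),\dots,\iota_c(U)$ are independent for general $\iota_1,\dots,\iota_c:E\to\C^p$.
\end{enumerate}
\end{prop}

When $c$ independent pieces are moved from $\C^{p+1}$ into $\C^p$, the limit of their sum contains $S^d\C^p$. The $\rho(p,c)$ dimensions that do not fit in that space appear in the quotient. We do not know the subspace that they span there, but we will only need its dimension.

\medskip
The next result deals with the second obstacle.

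\begin{prop}\label{prop:reserve}
Suppose that Assumption \ref{hyp:deg} holds. For every $\Lambda>0$, there are finite-dimensional spaces $P_0\subsetneq P$ and injective maps $\iota_1,\dots,\iota_c:E\to P$, with $c\ge1$, such that:
\begin{enumerate}
\item[(i)] the pieces $L_\pi(\iota_i;P)$ are independent, and their sum meets $S^dP_0$ in a subspace $B$ of dimension at least $\Lambda c$;
\item[(ii)] the subspaces $\iota_1(U),\dots,\iota_c(U)$ and $S^{d-1}P_0$ are independent.
\end{enumerate}
\end{prop}

Now let $V=P\oplus T_0$. By (ii), the sum of the pieces $L_\pi(\iota_i;V)$ meets $S^d(P_0\oplus T_0)$ in $B$ only. This intersection is nonzero and does not grow with $n$.

\subsection{Joins and secant varieties}

Under Assumption \ref{hyp:shape}, the tangent space to $X$ at a general point is a piece. This yields the following.

\begin{thm}\label{thm:join}
Suppose that Assumption \ref{hyp:deg} holds, that $n\ge n_0(d,k)$, and that $X_1,\dots,X_s\subset S^dV$ satisfy Assumption \ref{hyp:shape}. Then
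$$\dim\overline{X_1+\dots+X_s}=\min\Big(\sum_{i=1}^s\dim X_i,\ \sigma_d(n)\Big).$$
In particular, if $X\ne\{0\}$ satisfies Assumption \ref{hyp:shape}, none of its secant varieties is defective. The least $s$ such that a general form is a sum of $s$ elements of $X$ is $\lceil\sigma_d(n)/\dim X\rceil$.
\end{thm}

The bound of Blomenhofer and Casarotti (2023) holds for all $n$, but it locates this generic rank only up to an additive error of about $\dim X$, which is of order $n$. Theorem \ref{thm:join} removes the error when $n$ is large.

\section{Application to Arrondo and Bernardi (2011) and other decompositions}

\subsection{Products of linear forms}

By unique factorization, the Chow variety has dimension $d(n-1)+1$. It satisfies Assumption \ref{hyp:shape} with $k=d$. Hence, for $d\ge4$, $n\ge n_0(d,d)$ and every $s$, the closure of the set of sums of $s$ products of $d$ linear forms has dimension
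$$\min\Big(s\big(d(n-1)+1\big),\ \binom{n+d-1}{d}\Big).$$
This is the value conjectured by Arrondo and Bernardi. For instance, when $n$ is large, a general quartic is a sum of $\lceil\binom{n+3}{4}/(4n-3)\rceil$ products of linear forms, and of no fewer. Together with the theorem of Torrance and Vannieuwenhoven (2021) on cubics, this shows that the conjecture has at most finitely many counterexamples in each degree $d\ge3$.

\subsection{Other shapes}

Table \ref{tab} lists further cases. In each of them, the generic rank is $\lceil\sigma_d(n)/\dim X\rceil$ for $d\ge4$ and $n\ge n_0(d,k)$. In the third row, $f$ cannot be written in fewer than $k$ variables. Then $\iota(f)$ determines $\iota(E)$, so the fibres of $\iota\mapsto\iota(f)$ over injective maps are cosets of the stabilizer of $f$ in $\GL(E)$. Theorem \ref{thm:join} also covers any mixture of these shapes.

\begin{table}[h]
\centering
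\caption{Shapes covered by Theorem \ref{thm:join}}\label{tab}
\begin{tabular}{lcc}
\toprule
Summand & Variables & $\dim X$\\
\midrule
$\ell_1^{d_1}\cdots\ell_r^{d_r}$ & $r$ & $r(n-1)+1$\\
Any form in $k$ variables & $k$ & $\sigma_d(k)+k(n-k)$\\
$f(\ell_1,\dots,\ell_k)$ & $k$ & $kn-\dim\mathrm{Stab}(f)$\\
$d\times d$ determinant of linear forms & $d^2$ & $d^2(n-2)+2$\\
\bottomrule
\end{tabular}
\end{table}

\appendix
\section{Appendix}

Throughout, we use that the dimension of a sum of subspaces is lower semicontinuous. In an irreducible family, it is therefore maximal for general parameters.

\subsection{Proof of Proposition \ref{prop:sym}}

For $\nu\in\mathbb N^\tau$, let $h$ denote a tuple of elements of $G$, of which $\nu_i$ are attached to $Y_i$. Let $S(h)$ be the sum of the corresponding translates. We prove the following claim. If general translates with multiplicities $s=(s_i)$ are dependent, then for some $\nu\le s+(q-1)\mathbf 1$, a general $S(h)$ with multiplicities $\nu$ contains a nonzero $G$-stable subspace.

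\medskip
By dependence, there are $Y\in\{Y_1,\dots,Y_\tau\}$ and $\mu\le s$ such that $gY\cap S(h)\ne0$ for general $g$ and general $h$ with multiplicities $\mu$. Let $e(\nu)$ be the general dimension of
$$R(g,h):=gY\cap S(h)$$
when $h$ has multiplicities $\nu$. The function $e$ is nondecreasing and bounded by $q$, and $e(\mu)\ge1$. Hence, $e(\nu)=e(\nu+\mathbf 1)\ge 1$ for some $\nu=\mu+j\mathbf 1$ with $0\le j\le q-1$. Fix this $\nu$.

\medskip
Let $h'$ be obtained from a general $h$ by replacing one coordinate with a new general element. The space $gY\cap(S(h)+S(h'))$ has dimension between $e(\nu)$ and $e(\nu+\mathbf 1)$, hence equal to $e(\nu)$. It contains $R(g,h)$ and $R(g,h')$, which have that same dimension. Thus, $R(g,h)=R(g,h')$. Replacing the coordinates one at a time, we get $R(g,h)=R(g,\tilde h)$ for general $(g,h,\tilde h)$.

\medskip
Let $\Omega$ be the open set where $\dim S(h)$ is maximal, and fix a general $(g,\tilde h)$. The nonzero space $R(g,\tilde h)$ is contained in $S(h)$ for general $h$. Since this containment is a closed condition on $\Omega$, it holds for all $h\in\Omega$. Therefore, $\bigcap_{h\in\Omega}S(h)\ne0$. This intersection is $G$-stable, because $\Omega$ is stable under the diagonal action of $G$. The claim follows.

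\medskip
In (a), dependence would imply $D\le\sum_is_i\dim Y_i+\tau q(q-1)<D$. In (b), any $\lfloor\dim M/q\rfloor+1$ translates are dependent. By the claim and irreducibility, $\lfloor\dim M/q\rfloor+q$ general translates span $M$.

\subsection{Proof of Proposition \ref{prop:strength}}

Let $h=\min(\dim H,\dim Y)$, which we may assume positive. Choose independent $F_1,\dots,F_h\in H$ and independent $y_1,\dots,y_h\in Y$. Let $\mathcal F=((S^\delta\C^p)^*)^h$, and consider the subset
$$\mathcal R=\{(F_1\circ\iota,\dots,F_h\circ\iota):\ \iota\in\mathrm{Hom}(\C^p,V)\}\subset\mathcal F .$$
If the conclusion fails, the nonzero polynomial $(f_a)\mapsto\det(\langle f_a,y_b\rangle)$ vanishes on $\mathcal R$.

\medskip
Let $\Psi$ be a nonzero polynomial of least degree that vanishes on $\mathcal R$. One of its partial derivatives is nonzero and has lower degree, so it does not vanish on $\mathcal R$. Hence, there is $\iota_0$ such that the differential of $\Psi$ at $(F_a\circ\iota_0)_a$ is nonzero. Write this differential as $(f_a)\mapsto\sum_a\langle f_a,x_a\rangle$, with $x_a\in S^\delta\C^p$. Choose a linear form $\xi$ on $\C^p$ such that the numbers $c_a=\langle\xi^\delta,x_a\rangle$ are not all zero.

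\medskip
For $v\in V$ and $z\in\C$, let $\iota_z=\iota_0+z\,\xi(\cdot)v$. Then
$$F_a\circ\iota_z=F_a\circ\iota_0+\sum_{j=1}^\delta z^jf_{a,j}(v),$$
where the coordinates of $f_{a,j}(v)$ are homogeneous of degree $j$ in $v$, and $f_{a,\delta}(v)=F_a(v)\xi^\delta$. Expand the identity $\Psi((F_a\circ\iota_z)_a)=0$ by Taylor's formula, and take the coefficient of $z^\delta$. The linear term contributes $\sum_ac_aF_a(v)$. Every other contribution is a multiple of a product of at least two coordinates of the $f_{a,j}(v)$ with $1\le j\le\delta-1$.

\medskip
Thus, $\sum_ac_aF_a$ belongs to an ideal generated by at most $(\delta-1)h\,\sigma_\delta(p)\le r(\delta,p)$ homogeneous polynomials of degrees between $1$ and $\delta-1$. It is a nonzero element of $H$ of strength at most $r(\delta,p)$, a contradiction.

\subsection{Proof of Proposition \ref{prop:kill}}

(a) The polynomials of strength at most $r$ are parametrized by finitely many affine spaces of dimension at most $2rn^{\delta-1}$. Since $S^\delta V$ is irreducible, for each $F\ne0$ the set of $g$ such that $F$ annihilates $gY_i$ is a proper closed subset of $\GL(V)$. The set of tuples $(g_1,\dots,g_t)$ for which the conclusion fails therefore has dimension at most $2rn^{\delta-1}+t(n^2-1)<tn^2$.

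\medskip
(b) Let $F=\sum_{i=1}^ra_ib_i$ annihilate all the $(g_iY_i)\cdot V$, where $\deg a_i\le\deg b_i$. Then $\deg b_i\ge2$. By \eqref{eq:deriv}, every $\partial_vF$ annihilates all the $g_iY_i$. By (a), $\partial_vF=0$ whenever $\partial_vF$ has strength at most $2r$.

\medskip
If $v$ is in the kernel of all the $a_i$ of degree one, the product rule shows that $\partial_vF$ has strength at most $2r$, so $\partial_vF=0$. Hence, $F$ is a polynomial in the $a_i$ of degree one. So is $\partial_vF$, for every $v\in V$. As $\partial_vF$ has degree $\delta\ge2$, its strength is at most $r$, and it vanishes. Therefore, $F=0$.

\subsection{Proof of Proposition \ref{prop:transfer}}

Let $u=\dim U$. By Proposition \ref{prop:sym}, (i) and (ii) hold if
\begin{equation}\label{eq:window}
\frac{\sigma_d(p)}{N(p)}+N(p)\ \le\ c\ \le\ \frac{\sigma_d(p+1)}{N(p+1)}-N(p+1),
\end{equation}
and (iii) holds if $cu+u^2\le\sigma_{d-1}(p)$. The ratio $\sigma_d(p)/N(p)$ is a rational function of $p$ with leading term $p^{d-1}/(u\,d!)$. Its increment between $p$ and $p+1$ is thus of exact order $p^{d-2}$, whereas $N(p)=O(p)$. Since $d\ge4$, two consecutive integers $c$ satisfy \eqref{eq:window} for every large $p$. For these values, $cu\sim p^{d-1}/d!$ and $\sigma_{d-1}(p)\sim p^{d-1}/(d-1)!$, so (iii) holds for large $p$. Moreover, $\rho(p,c)>0$ by \eqref{eq:window}.

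\medskip
Consider the subgroup of $\mathbb Z$ generated by all these $\rho(p,c)$. For every large $p$, it contains $N(p)=\rho(p,c+1)-\rho(p,c)$, and hence $\sigma_d(p)$. The $d$-th finite difference of $p\mapsto\sigma_d(p)$ equals one. The subgroup is therefore $\mathbb Z$, and finitely many pairs suffice to generate it.

\subsection{Proof of Proposition \ref{prop:reserve}}\label{sub:reserve}

Let $m\ge k$ be large, $\dim P_0=(d-2)m$ and $P=P_0\oplus\langle\ell_1,\dots,\ell_m\rangle$. Let $p=\dim P=(d-1)m$ and $c=\lfloor\sigma_d(p)/N(p)\rfloor-N(p)$, and take $\iota_1,\dots,\iota_c$ general.

\medskip
By Proposition \ref{prop:sym}(a), the pieces are independent. Their sum has codimension less than $N(p)^2+N(p)=O(m^2)$ in $S^dP$. Hence, $\dim B\ge\sigma_d((d-2)m)-O(m^2)$, which is of order $m^d$. Since $c$ is of order $m^{d-1}$, (i) holds for large $m$.

\medskip
For (ii), let $G\subset\GL(P)$ be the stabilizer of $P_0$, acting on $M=S^{d-1}P/S^{d-1}P_0$. This group acts transitively on the maps $\iota:E\to P$ that are injective modulo $P_0$, and these maps are dense. The images of the $\iota_i(U)$ in $M$ are thus general $G$-translates of a subspace of dimension $u=\dim U$.

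\medskip
We now bound the dimension of a nonzero $G$-stable subspace $M'\subset M$. Fix a nonzero $x\in P_0$. The operators $x\,\partial/\partial\ell_i$ come from the Lie algebra of $G$, so they preserve $M'$. Let $y$ represent a nonzero element of $M'$, and view it as a polynomial in the $\ell_i$ with coefficients in the symmetric algebra of $P_0$. Let $\ell_i\ell^\beta$ be a monomial of maximal degree occurring in $y$. Then $x^{|\beta|}\partial^\beta y$ has degree one in $\ell_1,\dots,\ell_m$, and its coefficient of $\ell_i$ is nonzero. Hence, $M'$ meets $S^{d-2}P_0\otimes(P/P_0)$. This subspace is irreducible under $\GL(P_0)\times\GL_m$, so $M'$ contains it.

\medskip
It follows that $D\ge m\,\sigma_{d-2}((d-2)m)$. Since $cu+u^2\sim p^{d-1}/d!$,
$$\liminf_{m\to\infty}\frac{D}{cu+u^2}\ \ge\ d\Big(\frac{d-2}{d-1}\Big)^{d-2}>\frac de>1 .$$
By Proposition \ref{prop:sym}(a), the images of the $\iota_i(U)$ in $M$ are independent for large $m$. This is (ii).

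\subsection{Proof of Theorem \ref{thm:main}}

All constants below depend only on $(d,k)$, and $n$ is large in terms of them.

\paragraph{Step 1: reductions.}
The patterns with given values of $\dim A$ and $\dim U$ form a closed subvariety of a product of Grassmannians. The diagonal torus of $\GL(E)$ acts on it, and each orbit closure contains a fixed point. At a fixed point, $A$ and $U$ are spanned by monomials. We have $L_{g\pi}(\iota;V)=L_\pi(\iota g;V)$, and by \eqref{eq:split} a piece depends continuously on its pattern. Hence, the pieces of this monomial pattern are limits of pieces of the original one. By semicontinuity, we may assume that all the patterns are monomial, and we discard those with $A=0$. Let $\tau_0$ be the number of monomial patterns.

\medskip
Let $\Sigma=\sum_iN_{\pi_i}(n)$. If $\Sigma<\sigma_d(n)$, add pieces with $U=0$ and $\dim A=1$ until $\Sigma=\sigma_d(n)$. If the enlarged family spans $S^dV$, it is independent, and so is the original family. If $\Sigma\ge\sigma_d(n)+\kappa n$, delete pieces one at a time. It thus suffices to prove that general pieces span $S^dV$ when
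\begin{equation}\label{eq:mass}
\sigma_d(n)\le\Sigma<\sigma_d(n)+\kappa n .
\end{equation}

\paragraph{Step 2: the case where pieces of bounded dimension dominate.}
Suppose that the pieces with $U=0$ have total dimension at least $\Sigma/2$. Each has dimension at most $\kappa$, so their number is of order $n^d$. Set half of them aside. The other pieces have total dimension at most $\sigma_d(n)-\tau_0\kappa^2n^2$, so they are independent by Proposition \ref{prop:sym}(a). By Proposition \ref{prop:kill}(a), their annihilator has no nonzero element of strength at most $r(d,k)$. We now add the pieces set aside, one at a time. By Proposition \ref{prop:strength} and \eqref{eq:mass}, the final sum is $S^dV$.

\paragraph{Step 3: a filtration and four kinds of subspaces.}
Otherwise, some pattern $\pi=(A,U)$ with $u=\dim U\ge1$ occurs at least $c_0n^{d-1}$ times, where $c_0=1/(2\kappa\tau_0\,d!)$. Let $N=N_\pi$, and take $\mathcal P$ from Proposition \ref{prop:transfer}. There is $R_0\ge1$ such that every integer $R\ge R_0$ is a sum of at most $R$ of the numbers $\rho(p,c)$, repetitions being allowed. Let
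$$\tau_1=\tau_0+1+\#\mathcal P,\quad \kappa_1=\kappa\max_{(p,c)\in\mathcal P}c,\quad \eta=\frac1{8\kappa(d-1)!},\quad \Lambda=\frac{\tau_1\kappa_1^2+2}{\eta}.$$
Apply Proposition \ref{prop:reserve} with this $\Lambda$. Let $c_*$ be the resulting number of maps, and let $m=\dim P/P_0$. Note that $\tau_1$, $\kappa_1$ and $\eta$ were fixed before $m$ and $c_*$.

\medskip
Write $V=V_0\oplus\langle\ell_1,\dots,\ell_m\rangle$. Let $V_j=V_0\oplus\langle\ell_1,\dots,\ell_j\rangle$, $W_j=S^dV_j$ and $W_{-1}=0$. Let $Q\subset\GL(V)$ be the stabilizer of the flag $(V_j)$, a connected group. For a subspace $Z\subset S^dV$, let $\gr_jZ$ be the image of $Z\cap W_j$ in $W_j/W_{j-1}$. Then $\sum_j\dim\gr_jZ=\dim Z$, and $\gr_j(gZ)=g\,\gr_jZ$ for $g\in Q$.

\medskip
Call a subspace \emph{admissible} for a group of pieces if it is a limit, in the Grassmannian, of direct sums of pieces with the patterns of that group. This property is preserved by $\GL(V)$. We will partition the $s$ pieces into groups $\alpha$, and choose admissible subspaces $Z_\alpha$, such that for general $g_\alpha\in Q$,
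\begin{equation}\label{eq:goal}
\sum_\alpha g_\alpha\,\gr_jZ_\alpha=W_j/W_{j-1},\qquad j=0,\dots,m .
\end{equation}
Then $\sum_\alpha g_\alpha Z_\alpha=S^dV$. Since spanning is an open condition, the theorem follows. Fix an injective map $\iota_0:E\to V_0$. We use four kinds of admissible subspaces.

\medskip
\emph{Low pieces.} For any pattern $\pi'=(A',U')$, let $Z=L_{\pi'}(\iota_0;V)$. By \eqref{eq:split}, $\gr_0Z=L_{\pi'}(\iota_0;V_0)$, and $\gr_jZ$ is the class of $\ell_j\,\iota_0(U')$ for $j\ge1$.

\medskip
\emph{Pieces raised to level $j\ge1$.} Fix $y\in U$ and $\xi\in E^*$ with $\langle\xi^{d-1},y\rangle\ne0$. Let $\iota=\iota_0+\xi(\cdot)\ell_j$ and $Z=L_\pi(\iota;V)$. By \eqref{eq:split},
$$Z=L_\pi(\iota;V_0\oplus\langle\ell_j\rangle)\oplus\bigoplus_{i\ne j}\ell_i\,\iota(U).$$
Hence, $\dim\gr_iZ=u$ for $i>j$, and $\dim\gr_iZ\le u$ for $1\le i<j$. Moreover, $\gr_0Z$ does not depend on $j$. The coefficient of $\ell_j^{d-1}$ in $\iota(y)$ is nonzero, so $\iota(y)\cdot V_j$ injects into $W_j/W_{j-1}$. Therefore,
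$$\gamma_j:=\dim\gr_jZ-u\in[n/2,\kappa n].$$

\emph{Transfer clusters for level $j\ge1$.} Let $(p,c)\in\mathcal P$. Write $V_0=K\oplus T$ with $\dim K=p$, and let $K_j=K\oplus\langle\ell_j\rangle$. Take general $\iota_1,\dots,\iota_c:E\to K$ and $\xi_1,\dots,\xi_c\in E^*$, the same for all $j$. Let $\iota_i^z=\iota_i+z\,\xi_i(\cdot)\ell_j$. For $z\ne0$, the pieces $L_\pi(\iota_i^z;K_j)$ are independent, by Proposition \ref{prop:transfer}(ii) and a rescaling of $\ell_j$. By (iii), the spaces $\iota_i^z(U)$ are independent for all $z$. By \eqref{eq:split}, the pieces $L_\pi(\iota^z_i;V)$ are then independent for $z\ne0$.

Let $Z$ be the limit of their sum as $z\to0$, and let $U_*=\bigoplus_i\iota_i(U)$. Then
$$Z=Z_j\oplus U_*\cdot T\oplus\bigoplus_{i\ne j}\ell_iU_*,$$
where $Z_j\subset S^dK_j$ has dimension $cN(p+1)=cN(p)+cu$. The space $Z_j$ contains each $L_\pi(\iota_i;K)$, so it contains $S^dK$ by (i). Hence, $Z_j=S^dK\oplus Z'$ with $Z'\subset\ell_j\,S^{d-1}K_j$. It follows that $\gr_0Z=S^dK\oplus U_*\cdot T$, which does not depend on $j$, and that
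$$\dim\gr_jZ=cu+\rho(p,c),\qquad \dim\gr_iZ=cu\quad(i\ne0,j).$$

\emph{Reserve clusters.} Embed the spaces of Proposition \ref{prop:reserve} so that $V_0=P_0\oplus T_0$ and $P=P_0\oplus\langle\ell_1,\dots,\ell_m\rangle$. Let $Z$ be the sum of the $c_*$ pieces $L_\pi(\iota_i;V)$. It is direct, by \eqref{eq:split} and both parts of that proposition. Grading by the degree in $T_0$ and using part (ii), we get $\gr_0Z=B\subset S^dP_0$, with $\dim B\ge\Lambda c_*$.

\paragraph{Step 4: choice of the groups.}
Call $\sum_\alpha\dim\gr_jZ_\alpha$ the \emph{load} of level $j$. For $j\ge1$, let
$$b_j:=\dim W_j/W_{j-1}=\sigma_{d-1}(n-m+j)\sim n^{d-1}/(d-1)! .$$
We make the load of each level $j\ge1$ equal to $b_j$.

\medskip
Start with all the pieces low. The load of each level $j\ge1$ is then at most $\Sigma/(n-k)\sim n^{d-1}/d!$. Next, use low pieces of pattern $\pi$ to form $t=\lfloor\eta n^{d-2}/c_*\rfloor$ reserve clusters. This raises each load by at most $tc_*\kappa n\le n^{d-1}/(8(d-1)!)$. Since $d\ge4$, the load of each level $j\ge1$ is now at most $b_j/2$.

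\medskip
We then treat the levels $j=m,m-1,\dots,1$ in this order. Replacing a low piece of pattern $\pi$ by a piece raised to level $j$ increases the load of level $j$ by $\gamma_j$. It leaves the higher levels unchanged, and does not increase the loads of levels $1,\dots,j-1$. We make such replacements until $b_j$ exceeds the load of level $j$ by some $R\in[R_0,R_0+\kappa n)$. The number of replacements is of exact order $n^{d-2}$. Replacing $c$ low pieces of pattern $\pi$ by a transfer cluster for level $j$ increases the load of that level by $\rho(p,c)$, and changes no other level $i\ge1$. With at most $R=O(n)$ such clusters, the load of level $j$ becomes exactly $b_j$.

\medskip
In total, $O(n^{d-2})$ pieces have been modified. Thus, at least $c_0n^{d-1}/2$ low pieces of pattern $\pi$ remain. By \eqref{eq:mass}, the load $\Sigma_0$ of level $0$ satisfies
\begin{equation}\label{eq:load0}
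\dim W_0\le\Sigma_0<\dim W_0+\kappa n .
\end{equation}
For each $j$, condition \eqref{eq:goal} is open in $(g_\alpha)$, and the parameter space is irreducible. We may therefore check it separately for each level.

\paragraph{Step 5: the levels $j\ge1$.}
Every nonzero $Q$-stable subspace of $W_j/W_{j-1}$ contains the class of $\ell_jS^{d-1}V_0$. To see this, argue as in Appendix \ref{sub:reserve}. Represent a nonzero element by a form divisible by $\ell_j$, and choose a monomial $\ell_j\ell^\beta$ of maximal degree in $\ell_1,\dots,\ell_j$ that occurs in it. Applying $x^{|\beta|}\partial^\beta$, with $x\in V_0$ nonzero, gives a nonzero class in $\ell_jS^{d-1}V_0$. That space is irreducible under $\GL(V_0)$. Hence, Proposition \ref{prop:sym} applies to $W_j/W_{j-1}$ with $D\ge\sigma_{d-1}(n-m)=b_j-O(n^{d-2})$.

\medskip
Set aside half of the low pieces of pattern $\pi$. The other subspaces $\gr_jZ_\alpha$ take a bounded number of values and have dimension $O(n)$. Their total dimension is at most $b_j-c_0n^{d-1}/5$. Since $n^2=o(n^{d-1})$, Proposition \ref{prop:sym}(a) shows that their general translates are independent. Let $H$ be the annihilator of these translates, viewed as a space of polynomials $F\in(S^dV_j)^*$ that annihilate $W_{j-1}$. Then $\dim H$ equals $u$ times the number of pieces set aside. Define
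$$\mathrm{res}:H\to(S^{d-1}V_0)^*,\qquad \langle\mathrm{res}\,F,x\rangle=\langle F,\ell_jx\rangle .$$

We claim that $\mathrm{res}$ is injective. Let $I$ be the ideal of the polynomial functions on $V_j$ that vanish on $V_0$, and let $J$ be the part of $I^2$ of degree $d-1$. Then $\dim J\le m^2n^{d-3}$. Let $y'=\iota(y)$ be the form used to define the pieces raised to level $j$. Its coefficient of $\ell_j^{d-1}$ is nonzero. By rescaling $\ell_j$, we see that the span of $Qy'$ contains $\ell_j^{d-1}$. That span then contains $v^{d-1}$ for all $v\in V_j\setminus V_{j-1}$, so it equals $S^{d-1}V_j$. Consequently, each general translate of $y'$ imposes a nontrivial condition on any given nonzero subspace of $J$. The number of pieces raised to level $j$ exceeds $\dim J$, so no nonzero element of $J$ annihilates all the corresponding $g_\alpha y'$.

\medskip
Now let $F\in H$ satisfy $\mathrm{res}\,F=0$. Then $F$ annihilates $S^{d-1}V_0\cdot V_j$, that is, $F\in I^2$. It also annihilates each $(g_\alpha y')\cdot V_j$, so by \eqref{eq:deriv} every $\partial_vF$ annihilates each $g_\alpha y'$. For $v\in V_0$, we have $\partial_vF\in J$, and thus $\partial_vF=0$. Hence, $F$ is a polynomial on $V_j/V_0$. It follows that $\partial_vF\in J$ for all $v\in V_j$. All these derivatives vanish, so $F=0$. This proves the claim.

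\medskip
The space $\mathrm{res}(H)$ annihilates at least $c_0n^{d-1}/5$ general $\GL(V_0)$-translates of $\iota_0(U)$, which come from the low pieces that were not set aside. By Proposition \ref{prop:kill}(a) with $\delta=d-1$, it has no nonzero element of strength at most $r(d-1,k)$. We add the pieces set aside, one at a time. By Proposition \ref{prop:strength} and the injectivity of $\mathrm{res}$, each of them lowers the dimension of the annihilator by $u$. The final annihilator is zero, which proves \eqref{eq:goal} for level $j$.

\paragraph{Step 6: the level $0$.}
The group $Q$ acts on $W_0=S^dV_0$ through all of $\GL(V_0)$, so $W_0$ is irreducible. Set aside the $t$ reserve clusters. By Step 3, the other subspaces $\gr_0Z_\alpha$ take at most $\tau_1$ values and have dimension at most $\kappa_1n$. By \eqref{eq:load0}, their total dimension is at most
\begin{align*}
\dim W_0+\kappa n-\Lambda tc_*&\le\dim W_0+\kappa n+\Lambda c_*-(\tau_1\kappa_1^2+2)n^{d-2}\\
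&\le\dim W_0-\tau_1\kappa_1^2n^2,
\end{align*}
where the last inequality uses $d\ge4$. By Proposition \ref{prop:sym}(a), their general translates are independent.

\medskip
These translates include at least $c_0n^{d-1}/2$ subspaces that contain a general translate of $\iota_0(U)\cdot V_0$. By Proposition \ref{prop:kill}(b) with $\delta=d-1$, their annihilator has no nonzero element of strength at most $r(d,\dim P_0)$. We finally add the $t$ general translates of $B\subset S^dP_0$, one at a time. By Proposition \ref{prop:strength}, the resulting sum has dimension $\min(\Sigma_0,\dim W_0)=\dim W_0$. This proves \eqref{eq:goal} for level $0$, and completes the proof.

\subsection{Proof of Theorem \ref{thm:join}}

Let $X$ satisfy Assumption \ref{hyp:shape}, and view $E$ as a subspace of $V$. The action map $\GL(V)\times(X\cap S^dE)\to X$ is surjective. Hence, it is dominant on $\GL(V)\times X_0$ for some irreducible component $X_0$ of $X\cap S^dE$. By generic smoothness and equivariance, a general $f\in X_0$ is a smooth point of $X$, and
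$$T_fX=T_fX_0+\mathfrak{gl}(V)\cdot f=T_fX_0+U\cdot V,$$
where $U\subset S^{d-1}E$ is the span of the first partial derivatives of $f$. Let $\pi=(T_fX_0+E\cdot U,\,U)$. Then $T_{gf}X=L_\pi(g|_E;V)$ for all $g\in\GL(V)$, and $N_\pi(n)=\dim X$.

\medskip
Apply this to each $X_i$, obtaining points $f_i$ and patterns $\pi_i$. At $(g_1f_1,\dots,g_sf_s)$, the differential of the addition map $X_1\times\dots\times X_s\to S^dV$ has image $\sum_iL_{\pi_i}(g_i|_E;V)$. By Theorem \ref{thm:main}, this image has dimension $\min(\sum_i\dim X_i,\sigma_d(n))$ for general $g_i$. The image of the addition map has at least that dimension, and it cannot have a larger one. The statement on the generic rank follows by taking all the $X_i$ equal to $X$.

\end{document}
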